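\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathbf e}
\newcommand{\tO}{\widetilde O}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Failure of global linearization]{Failure of global linearization for the quasiperiodically forced Arnold circle map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the theorems of Denjoy and of Herman--Yoccoz both fail for analytic quasiperiodically forced circle diffeomorphisms with Diophantine rotation vector. The counterexamples belong to the forced Arnold family and have arbitrarily small parameters. Some are conjugate to the translation by a H\"older homeomorphism which is singular on every fibre. Others are semi-conjugate but not conjugate to it. Both phenomena survive analytic perturbation of the family, and both occur arbitrarily near every translation of the torus.
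\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$. A quasiperiodically forced (qpf) circle diffeomorphism homotopic to the identity is a diffeomorphism of $\T^2$ with a lift
\begin{equation}\label{qpf}
F(\varphi,x)=(\varphi+\alpha,\ x+f(\varphi,x)),
\end{equation}
where $\alpha$ is irrational and $f:\T^2\to\R$. The standard example, a model of an oscillator driven at two frequencies \cite{DGO}, is the qpf Arnold circle map
\begin{equation}\label{arnold}
F(\varphi,x)=(\varphi+\alpha,\ x+p+b\cos2\pi x+c\cos2\pi\varphi).
\end{equation}
All orbits of \eqref{qpf} have the same mean speed $\rho$ in the $x$ direction, the \emph{fibred rotation number} \cite{He83}. We write $(\alpha,\rho)\in DC(\tau)$ if for some $\gamma_0>0$
\[
|k_0+k_1\alpha+k_2\rho|\ge\gamma_0|k|^{-\tau}\qquad\text{for all }k\in\Z^3\setminus\{0\}.
\]
The basic problem is to compare $F$ with the translation $T_{\alpha,\rho}$ by $(\alpha,\rho)$. By a \emph{semi-conjugacy} we mean a continuous map $\Pi(\varphi,x)=(\varphi,\pi(\varphi,x))$ such that $\pi-x$ is $\Z^2$-periodic, $\pi$ is nondecreasing in $x$, and $\Pi\circ F=T_{\alpha,\rho}\circ\Pi$.

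Without forcing, the answer is classical. For a $C^2$ circle diffeomorphism with irrational rotation number, Poincar\'e's semi-conjugacy is a homeomorphism (Denjoy \cite{De}). If the map is analytic and the rotation number is Diophantine, this homeomorphism is analytic. Arnold \cite{Ar} proved this near rotations, and Herman and Yoccoz \cite{He79,Yo} proved it in general.

With forcing, Poincar\'e's theorem and Arnold's theorem have analogues. J\"ager and Stark \cite{JS} showed that, for rationally independent $1,\alpha,\rho$, a semi-conjugacy exists as soon as orbits deviate boundedly from those of $T_{\alpha,\rho}$. An analytic $F$ with Diophantine rotation vector is analytically linearizable if it is close enough to $T_{\alpha,\rho}$, the threshold depending on $\gamma_0$ and $\tau$ \cite{He79,He83}. Krikorian, Wang, You and Zhou \cite{KWYZ} extended this local theory, in the form of rotations reducibility, to many Liouvillean base frequencies.

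For projective actions of $SL(2,\R)$ cocycles there is also a global theory. For almost every $(\alpha,\rho)$, an analytic cocycle which is continuously conjugate to a constant rotation is analytically conjugate to it \cite{AK}; see also \cite{AFK}. This leaves two questions about nonlinear analytic maps with Diophantine rotation vector. Is a semi-conjugacy always a conjugacy? Is a conjugacy always smooth?

The second question was asked for general smooth torus diffeomorphisms by Fayad and Krikorian \cite[Question 1]{FK}. They also asked its semi-local version, for maps in a neighbourhood of the translations that does not depend on the rotation vector \cite[Question 3]{FK}. Forni and Kanigowski \cite{FoK} disproved a related rigidity conjecture, but their example on $\T^2$ has a Liouvillean coordinate.

On the first question, J\"ager and Keller \cite{JK} showed that Denjoy's argument gives transitivity. Rees \cite{Re} and B\'eguin, Crovisier, J\"ager and Le Roux \cite{BCJL} constructed qpf homeomorphisms with a non-injective semi-conjugacy. Smooth and analytic torus diffeomorphisms that are semi-conjugate but not conjugate to a minimal translation were built in \cite{WZ,WY}. These are Anosov--Katok constructions with Liouvillean rotation vector, and are not of the form \eqref{qpf}.

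We prove that both answers are negative, already in the family \eqref{arnold}.

\begin{Theorem}\label{main}
Let $\epsilon>0$. For each of the two properties below, there are uncountably many $(\alpha,\rho)\in DC(4)\cap(0,\epsilon)^2$ for which one can find $p,b,c\in(0,\epsilon)$ such that the Arnold map \eqref{arnold} has fibred rotation number $\rho$ and has that property.
\begin{enumerate}
\item[(a)] $F$ is conjugate to $T_{\alpha,\rho}$ by a homeomorphism $\Pi=(\varphi,\pi)$. Both $\Pi$ and $\Pi^{-1}$ are H\"older, but $\partial_x\pi=0$ almost everywhere on every fibre. The unique invariant measure of $F$ is singular, so $F$ is not $C^1$ conjugate to a translation.
\item[(b)] $F$ is semi-conjugate to $T_{\alpha,\rho}$, and the semi-conjugacy collapses a segment of a fibre. The map $F$ is not topologically conjugate to a translation.
\end{enumerate}
Moreover, for each of these vectors there are $s,\delta>0$ with the following property. Add to the second coordinate of \eqref{arnold} any real analytic function on $\T^2$ bounded by $\delta$ on $\{|\Im\varphi|,|\Im x|\le s\}$. Then the same conclusion holds for suitable $p,b,c$.
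\end{Theorem}

\begin{Remark}
Part (a) answers Question 1 of \cite{FK} and its semi-local version in the negative, with a trigonometric polynomial. These maps are not $C^1$ rotations reducible, since they have no absolutely continuous invariant measure. By the local theorem \cite{Ka}, they also cannot be brought arbitrarily $C^\infty$ close to $T_{\alpha,\rho}$ by smooth conjugacies homotopic to the identity; compare \cite[Question 2]{FK}.
\end{Remark}

\begin{Remark}
The last assertion says that three parameters suffice to meet either behaviour in a robust way. The pathology thus has finite codimension. It is not produced by an infinite sequence of perturbations.
\end{Remark}

\begin{Remark}
The rotation vectors come out of the construction. We do not know whether every Diophantine vector occurs. We also do not claim that the maps in (b) fail to be minimal.
\end{Remark}

\begin{Corollary}\label{dense}
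Let $s>0$. Every translation of $\T^2$ is a uniform limit on $\{|\Im\varphi|,|\Im x|\le s\}$ of entire qpf circle diffeomorphisms which have rotation vector in $DC(4)$ and satisfy (a). The same holds for (b).
\end{Corollary}

The proof exhibits a set of analytic maps, far from translations, which renormalization sends across itself. Several ingredients have precedents. Renormalization by a change of basis in an abelian action is used as in \cite{AK}. Parabolic passages were used to obtain analytic non-rigidity by Avila \cite{Av}, for critical circle maps. A semiclassical model that reproduces itself goes back to work on Harper's equation \cite{HS}. The richness of renormalizations of maps near the identity is the theme of \cite{BGH}. Parameters are selected by a covering argument as in \cite{ZG}. The new ingredient is the pair of resonances described in Section 3, which keeps the nonlinearity from decaying although the rotation vector is Diophantine.

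\section{Notations and preliminaries}

\subsection{Conventions.}
We put $\e(t)=e^{2\pi it}$. The parameter $\nu$ is always assumed large. Unless stated otherwise, the constants in $C$, $O(\cdot)$ and $\asymp$ are absolute, and $o(1)$ tends to $0$ as $\nu\to\infty$, uniformly in all other data. We write $A\lesssim B$, or $A=\tO(B)$, if $|A|\le\nu^{o(1)}B$. In particular, powers of $\ln\nu$ are $\tO(1)$.

\subsection{Bounded deviations.}

\begin{Proposition}[\cite{JS}]\label{js}
Let $F$ be as in \eqref{qpf}. Suppose that $x(F^kz)-x(z)-k\rho$ is bounded in $z$ and $k$, and that $1,\alpha,\rho$ are rationally independent. Then $F$ has a semi-conjugacy to $T_{\alpha,\rho}$.
\end{Proposition}

\subsection{Oscillatory sums.}
We use van der Corput's estimates.

\begin{Lemma}[{\cite[Ch.~V, \S4]{Zy}}]\label{vdc}
Let $\phi$ be real and $C^2$ on an interval $I$, and let $0<\delta\le1$.
\begin{enumerate}
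\item If $\phi'$ is monotone and stays at distance at least $\delta$ from $\Z$, then $|\sum_{k\in I}\e(\phi(k))|\le C/\delta$.
\item If $|\phi''|\ge\delta$, then $|\sum_{k\in I}\e(\phi(k))|\le C(1+\operatorname{osc}_I\phi')\,\delta^{-1/2}$.
\end{enumerate}
The same holds for $\int_I\e(\phi)$, with $\{0\}$ in place of $\Z$ in (1) and without the oscillation term in (2).
\end{Lemma}

By partial summation, one may insert an amplitude at the cost of its supremum plus its total variation.

\subsection{The horn map of $ze^z$.}
In the coordinate $W=-1/z$, the parabolic map $ze^z$ becomes $\phi_\infty(W)=We^{1/W}$. Its attracting and repelling Fatou coordinates $U_+$ and $U_-$ satisfy $U_\pm\circ\phi_\infty=U_\pm+1$. On a lower half-plane, the horn map has an expansion
\[
U_+\circ U_-^{-1}(\zeta)=\zeta+\sum_{m\ge0}A_m\e(-m\zeta).
\]

\begin{Lemma}[\cite{Sh}; see also {\cite[\S1]{Ch}}]\label{horn}
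We have $A_1\ne0$.
\end{Lemma}

We recall the reason. The map $ze^z:\mathbb C^*\to\mathbb C^*$ is a branched covering with one critical value. So the horn map, written in the coordinate $\e(-\zeta)$ and normalized to be tangent to the identity, has just one singular value in $\mathbb C^*$. By Fatou's theorem it has only one attracting petal, which means that $A_1\neq0$.

\subsection{A class of fibred maps.}
For a real analytic function $f(x,t)$ on $\T^2$, define a map of $\R^2$ by
\[
F_{\nu,\alpha,f}(\varphi,x)=\big(\varphi+\alpha,\ x+\nu^{-1}f(x,t)\big),\qquad t=\nu x-\varphi .
\]
The number $\nu$ need not be an integer. This map commutes with
\[
P(\varphi,x)=(\varphi-1,x)\qquad\text{and}\qquad Q(\varphi,x)=(\varphi+\nu,x+1).
\]
Put
\[
\kappa=\nu^{-3/5},\qquad \varepsilon=\nu^{-7/3}/\kappa=\nu^{-26/15}.
\]
For $w=\sum w_{k,l}\,\e(kx+lt)=\sum w_l(x)\e(lt)$ we use the algebra norm
\[
\|w\|_\nu=\sum_{k,l}|w_{k,l}|\,e^{2\pi|k|}\kappa^{-|l|}.
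\]
We consider real functions
\begin{equation}\label{form}
f(x,t)=\mu+Bq(x)+a\cos2\pi t+r(x,t),
\end{equation}
where $\min q=0$, $\max q=1$, $r_{0,1}=0$, and $r_{k,0}=0$ for all $k$. Let $\mathcal K(\nu)$ be the set of such pairs $(q,r)$ with
\[
\|q-\cos^2\pi x\|_\nu\le\nu^{-2/5},\qquad \|r\|_\nu\le\varepsilon\nu^{-1/50}.
\]
It is compact for uniform convergence on $\T^2$. Let $\mathcal I(\nu)$ be the box of triples $(\mu,B,a)$ with
\begin{gather*}
|\mu\nu-1|\le\nu^{-3/8},\qquad (\ln\nu)^{-1}\le a\nu^{7/3}\le\ln\nu,\\
\tfrac43\,\nu(1-B)^{3/2}=(\tfrac23+\lambda)\ln\nu\quad\text{for some }|\lambda|\le\tfrac1{200}.
\end{gather*}
We identify $\mathcal F(\nu)=\mathcal I(\nu)\times\mathcal K(\nu)$ with the corresponding set of functions \eqref{form}.

Let $\mathcal I,\mathcal I'$ be boxes in $\R^3$. Consider a continuous map $\mathcal I\to\R^3$, possibly depending on further variables. We say that it \emph{crosses} $\mathcal I'$ if, after a permutation of coordinates, the following holds for $i=1,2,3$. The $i$-th component lies below the $i$-th interval of $\mathcal I'$ on one of the two $i$-th faces of $\mathcal I$, and above it on the other.

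\section{Outline of the proof}

For $f\in\mathcal F(\nu)$ and $\alpha\approx1/\nu$, think of $F_{\nu,\alpha,f}$ as moving a point around the circle with velocity about $\nu^{-1}(\mu+B\cos^2\pi x)$, over a weak ripple of wavelength $1/\nu$. One turn takes about $\nu^{3/2}$ iterates. The renormalized map records how this time depends on the starting point. At each iterate the phase $t$ of the ripple advances by about $\mu+B\cos^2\pi x-\alpha$. The ripple therefore averages out, except where this number is close to an integer. There are two such places.

At the \emph{bottleneck} $x=1/2$ the number is close to $0$. The point travels with the ripple for about $\nu^{4/3}$ iterates. This changes the passage time by a cosine of amplitude about $a\nu^{7/3}$, which becomes the new term $Bq$.

At the \emph{fast point} $x=0$ the number is slightly less than $1$. An exact resonance would multiply every harmonic of the ripple by about $\nu^{2/3}$. We stop just short of it, in the tail of an Airy function, where the $l$-th harmonic receives a further factor of about $\nu^{-2l/3}$. The first harmonic is then reproduced and all the others are damped. This gives the new ripple. The damping is the reason why only finitely many parameters have to be adjusted.

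Thus $a$ controls the new $B$, the number $B$ controls the new $a$, and $\mu$ controls the new $\mu$. A degree argument gives maps that can be renormalized forever. The Arnold family enters this regime after one step, in which the forcing supplies the term $Bq$ and the horn map supplies the ripple.

Each step loses only a power of $\nu$ in the small divisors, so the rotation vector is Diophantine. Each step also distorts the fibres strongly, so the semi-conjugacy is singular. Finally, the change of coordinates from the next level $\nu'$ to the level $\nu$ has maximal fibre derivative close to $B\nu'/\nu$. If $\nu$ is kept constant this is less than $1$, which gives (a). If $\nu$ grows slowly it is greater than $1$, which gives (b).

\section{The inductive step}

\subsection{Basic proposition.}
We first construct Fatou coordinates. Let $0<\alpha\le1$ and
\[
S(\xi,u)=(\xi,u+1),\qquad E_\psi(\xi,u)=\big(\xi+\alpha\psi(\xi,u),\ u+\psi(\xi,u)\big).
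\]
The maps $E_\psi$ are those that preserve $\alpha u-\xi$. Functions of $(\xi,u)$ are $1$-periodic in $\xi$ and real on the reals. Put $\mathcal Q(d,r)=\{|\Im\xi|<d,\ |\Re u|<r,\ |\Im u|<r\}$.

\begin{Proposition}\label{fatou}
Let $R\ge10$, and let $v$ be holomorphic on $\mathcal Q(5,R)$ with $R^2\sup|v|$ small enough. Then there is $\psi$, holomorphic on $\mathcal Q(4,R-1)$ and depending continuously on $v$, such that
\[
|\psi|\le CR^2\sup|v|,\qquad SE_v\circ E_\psi=E_\psi\circ S\quad\text{on }\mathcal Q(4,R-2).
\]
\end{Proposition}

\begin{proof}
Let $v$ be given on $\mathcal Q(d,r)$, and let $\hat v$ be its primitive in $u$ vanishing at $u=0$. Integrating over the boundary of the square,
\[
v(\xi,u)=\frac1{2\pi i}\oint\frac{\hat v(\xi,\zeta)}{(\zeta-u)^{2}}\,d\zeta .
\]
Replace the kernel by $-\sum_{k\ge0}(\zeta-u-k)^{-2}$ on the left side of the square, and by $\sum_{k\ge1}(\zeta-u+k)^{-2}$ on the other three sides. The resulting function $\psi$ solves $\psi\circ S-\psi=v$. It is bounded by $CR^2\delta^{-2}\sup|v|$ on $\mathcal Q(d,r-\delta)\cup S\mathcal Q(d,r-\delta)$.

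Now $E_\psi^{-1}SE_vE_\psi=SE_{\tilde v}$, where
\[
\tilde v+(\psi\circ S\circ E_{\tilde v}-\psi\circ S)=v\circ E_\psi-v .
\]
If $R^2\delta^{-3}\sup|v|$ is small, Cauchy's estimates and the contraction principle give $\tilde v$ on $\mathcal Q(d-3\delta,r-3\delta)$, with $|\tilde v|\le CR^2\delta^{-3}\sup|v|^2$. Iterate with $\delta=2^{-k}/10$, $k\geq 0$. The convergence is quadratic and uniform in $v$, and the composed conjugacies converge to the required $E_\psi$.
\end{proof}

\subsection{Renormalization step.}\label{step}
Let $\nu,\nu',\alpha,\alpha'$ and the integers $n,N$ satisfy
\begin{equation}\label{data}
\begin{gathered}
|\nu'-\nu|\le2\nu^{1/3}\ln\nu,\qquad |N-\nu^{3/2}|\le10\nu,\\
\alpha=\frac1{\nu'-1},\qquad \alpha'=\frac{\nu-n}{\alpha}-N\in(0,1).
\end{gathered}
\end{equation}
Objects of the next level carry a prime. The function $G$ in the following statement is defined in Section \ref{prep}.

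\begin{Proposition}\label{renorm}
There is a continuous map $\mathcal R:\mathcal F(\nu)\to\R^3\times\mathcal K(\nu')$ whose first component crosses $\mathcal I(\nu')$, with the following property. Let $F=F_{\nu,\alpha,f}$ and $F'=F_{\nu',\alpha',\mathcal Rf}$. There is an analytic diffeomorphism $h:(\varphi',x')\mapsto(\varphi,x)$ of $\R^2$ such that:
\begin{enumerate}
\item $hP'h^{-1}=F$, \ $hQ'h^{-1}=PF^{-1}$, \ and \ $hF'h^{-1}=Q^{-1}P^{-n}F^N$.
\item $\varphi=-\alpha\varphi'+\mathrm{const}$, and $x$ increases with $x'$. For some function $\hat u=x'/\alpha-\varphi'+\mathrm{const}$ we have $h\{0\le\hat u<1\}\subset\{|x|\le1\}$.
\item Where $|x|\le100$, we have
\[
\frac{\partial x}{\partial x'}=\frac{G(x)}{\alpha\nu}\big(1+O(\nu^{-4/5})\big),
\]
and $\partial x/\partial\varphi'$ is bounded in terms of an upper bound for $\nu$.
\end{enumerate}
\end{Proposition}

The rest of Section \ref{step} is the proof.

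\subsubsection{Straighten the averaged map.}\label{prep}
Write $f=g+w$ with $g=\mu+Bq$. Then $\|w\|_\nu\lesssim\varepsilon$. Let $x+\mathcal E(G)/\nu$ denote the time-one map of $\dot x=G(x)/\nu$. On bounded sets of holomorphic functions, $G\mapsto\mathcal E(G)-G$ is $O(1/\nu)$ and $O(1/\nu)$-Lipschitz, at the price of narrowing the strip. Start from $G=g$ and replace $G$ ten times by $G+g-\mathcal E(G)$. On $|\Im x|\le1/2$ we obtain
\[
\mathcal E(G)=g+O(\nu^{-10}),\qquad G=\cos^2\pi x+O(\nu^{-2/5}).
\]
On $\R$ we have $\mathcal E(G)=G\cdot(1+O(1/\nu))$, hence $G=g\cdot(1+O(1/\nu))$. So $G$ has exactly two critical points on $\T$: a maximum $x_*$ near $0$, with $G(x_*)=B+O(1/\nu)$, and a minimum $x_b$ near $1/2$. Moreover
\begin{equation}\label{G}
G(x)=\big(\mu+\sin^2\pi(x-x_b)\big)\big(1+O(\nu^{-2/5})\big),\qquad x\in\R .
\end{equation}

Let $X(u)$ solve $\dot X=G(X)/\nu$ with $X(0)=x_*$. It is holomorphic for $|\Im u|\le\nu/C$, and $X(u+T)=X(u)+1$, where
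\begin{equation}\label{T}
T=\nu\int_0^1\frac{dx}{G}=\nu\mu^{-1/2}\big(1+O(\nu^{-2/5})\big).
\end{equation}
Put $\gamma=G\circ X$ and $\Phi(u)=\nu X(u)-\alpha u$. Then
\[
\Phi'=\gamma-\alpha,\qquad \gamma'/\gamma=O(1/\nu),\qquad \Phi^{(k)}=O(\nu^{1-k})\quad(1\le k\le4).
\]
We use the coordinates $(\xi,u)$ given by
\begin{equation}\label{coord}
x=X(u),\qquad\varphi=\alpha u-\xi .
\end{equation}
In them $t=\xi+\Phi(u)$, $P(\xi,u)=(\xi+1,u)$ and $Q(\xi,u)=(\xi+\alpha T-\nu,u+T)$. Also $F=SE_v$ with $v(\xi,u)=V(u,t)$, where
\[
\int_0^{V}\gamma(u+1+z)\,dz=w(X(u),t)+O(\nu^{-10}).
\]
The last term does not depend on $t$. Let $W$ be the right side divided by $\gamma(u+1)$. Inverting the power series gives
\begin{equation}\label{V}
V=W+\sum_{k\ge2}\beta_k(u)W^k,\qquad |\beta_k|\le(C/\nu)^{k-1}.
\end{equation}
Let $\partial=\alpha\partial_\xi+\partial_u$ be the derivative along fibres, so that $\partial v=\partial_uV+\gamma\,\partial_tV$. Put
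\[
R=\ln^3\nu,\qquad L=[\nu\ln^2\nu].
\]
Since $|\gamma|\ge1/(C\nu)$, we have
\begin{equation}\label{v}
|v|\le Ca/|\gamma|,\quad|\partial v|\le Ca\qquad\text{if }|\Im t|\le6\text{ and }|\Im u|\le R .
\end{equation}
In particular $F$ is a diffeomorphism of $\R^2$. Along its orbits, $x$ increases from $-\infty$ to $\infty$ by steps at most $2/\nu$.

By \eqref{G}, $\gamma(s)\asymp(1+s^2/\nu^2)^{-1}$ for real $|s|\le3L$. So $\gamma\asymp\ln^{-4}\nu$ near $\pm L$. On the boxes $S^{\pm L}\mathcal Q(5,R)$ we therefore have $|\Im t|\le6$ and $v\lesssim\nu^{-7/3}$. Proposition \ref{fatou} gives maps $\Psi_\pm=E_{\psi_\pm}$ on the slightly smaller boxes, with
\begin{equation}\label{psi}
F\Psi_\pm=\Psi_\pm S,\qquad\psi_\pm\lesssim\nu^{-7/3}.
\end{equation}
The first relation extends $\Psi_\pm$ to analytic diffeomorphisms of $\R^2$. The transition maps
\[
K_1=\Psi_+^{-1}\Psi_-,\qquad K_2=(Q\Psi_-Q^{-1})^{-1}\Psi_+
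\]
preserve $\varphi$ and commute with $S$ and $P$. Hence $K_i=E_{\Delta_i}$, where $\Delta_i$ is $1$-periodic in both variables. By construction,
\begin{equation}\label{mono}
\Psi_-^{-1}Q^{-1}\Psi_-=Q^{-1}K_2K_1 .
\end{equation}
The variables of the next level will be $x'=\xi$ and $t'=\xi+u$.

\subsubsection{Passage through the fast region.}

\begin{Lemma}\label{top}
There is a number $A$ with $|A|=\nu^{-7/3-\lambda+o(1)}$ such that, as a function of $(x',t')$,
\[
\|\Delta_1-A\e(t')-\bar A\e(-t')\|_{\nu'}\lesssim\varepsilon\nu^{-1/15}.
\]
\end{Lemma}

\begin{proof}
Put $\vartheta=1-\Phi'$ and $\sigma=\vartheta(0)$. Then $\sigma=1-B+O(1/\nu)\asymp(\ln\nu/\nu)^{2/3}$. For real $|s|\le2L$, the function $\vartheta$ is less than $1$ and is monotone on each side of $0$. Since $\Phi''=(GG')(X)/\nu$, we have there
\begin{equation}\label{theta}
\vartheta(s)-\sigma\asymp\min(1,s^2/\nu^2),\qquad |s|/\nu^2\lesssim|\Phi''(s)| .
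\end{equation}
Write $V=\sum V_l(u)\e(lt)$. Let $\varepsilon_l=\kappa^{-|l|}\sup|V_l|$, the supremum being taken over $|\Re u|\le3L$, $|\Im u|\le\nu/C$. By \eqref{V},
\begin{equation}\label{Vl}
\sum_l\varepsilon_l\lesssim\varepsilon,\qquad\varepsilon_0\lesssim\varepsilon^2/\nu,\qquad V_1(u)=\tfrac a2(1+o(1))\ \text{ for }|u|\le\nu^{3/4}.
\end{equation}

\smallskip\noindent\emph{Step 1: the complex domain.}
Define $H,H'$ by $e^{2\pi H}=\nu^{3/5}$ and $e^{2\pi H'}=\nu'^{3/5}$. We work on the domain
\[
|\Re u|\le2,\qquad|\Im\xi|\le3,\qquad|\Im(\xi+u)|\le H'.
\]
For $-L\le k<L$ and complex $|\delta|\le\nu^{-2/3}$, put $v_k(\delta)=v(\xi+\alpha\delta,u+k+\delta)$. Write $u+k+\delta=s+iy$, so that $y=O(\ln\nu)$. At this point,
\[
\Im t=\vartheta(s)\Im\xi+(1-\vartheta(s))\Im(\xi+u)+O(\nu^{-2/3}).
\]
Since $H'-H=O(\nu^{-2/3}\ln\nu)=o(\sigma H)$, we get $|\Im t|\le H(1-0.99\,\vartheta(s))$. Therefore
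\begin{equation}\label{weight}
|V_l\,\e(lt)|\le\varepsilon_l\,\kappa^{0.99|l|\vartheta(s)} .
\end{equation}
Fix $u$ and $\Im\xi$. Let $\mathcal A$ be the algebra of absolutely convergent Fourier series in $\Re\xi$, with its usual norm. By \eqref{weight}, $\|v_k(\delta)\|_{\mathcal A}\lesssim\varepsilon$.

\smallskip\noindent\emph{Step 2: partial sums.}
Let $Z_k(\delta)=\sum_{k\le i<L}v_i(\delta)$. We claim that
\begin{equation}\label{key}
\|dZ_k/d\delta\|_{\mathcal A}\lesssim\varepsilon\nu^{2/3}.
\end{equation}
The $l$-th Fourier term of $dv_i/d\delta$ is $(V_l'+2\pi\sqrt{-1}\,l\gamma V_l)\e(lt)$. By Cauchy's estimate, the terms with $V_l'$ have sum $\lesssim\varepsilon_lL/\nu\lesssim\varepsilon_l$. It remains to show that $|l|\,|\sum_i\gamma V_l\e(lt)|\lesssim\varepsilon_l\nu^{2/3}$ for $l\neq0$.

By \eqref{weight}, the indices with $|l|\vartheta(s)\ge5$ contribute at most $C\varepsilon_lL\sigma^{-1}\kappa^{4}\le\varepsilon_l$. Other indices occur only if $|l|\le5/\sigma\le\nu^{2/3}$. In that case write
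\[
\Phi(s+iy)=\Phi(s)+iy\Phi'(s)+\Xi(s),\qquad \Xi\lesssim\nu^{-1},\quad \Xi'\lesssim\nu^{-2}.
\]
The factor $\gamma V_l\,\e(l\Xi)$ has supremum and variation $\lesssim\sup|V_l|$. The factor $e^{-2\pi ly\Phi'(s)}$ is monotone on each side of $0$. So on any interval we may apply Lemma \ref{vdc} with the phase $l\Phi(s)$. Up to a factor $\tO(1)$, the cost of the amplitude is the maximum of the right side of \eqref{weight} on that interval.

Where $|l|\vartheta\le0.9$, the derivative $l\Phi'=l-l\vartheta$ is at distance at least $|l|\sigma/9$ from $\Z$. By Lemma \ref{vdc}(1), the contribution is $\lesssim\varepsilon_l/\sigma\le\varepsilon_l\nu^{2/3}$.

Where $0.9\le|l|\vartheta\le5$, use the trivial bound for $|s|\le(\nu^2/|l|)^{1/3}$. Elsewhere use Lemma \ref{vdc}(2) and \eqref{theta}. The exponential sums are $\lesssim(\nu^2/|l|)^{1/3}$, so the contribution is
\[
\lesssim\varepsilon_l\,\kappa^{0.89}|l|^{2/3}\nu^{2/3}\le\varepsilon_l\,\nu^{-0.53+4/9+2/3}\le\varepsilon_l\nu^{2/3}.
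\]
This proves \eqref{key}.

\smallskip\noindent\emph{Step 3: reduction to first order.}
We compute $K_1$ from $K_1S^{L}=\Psi_+^{-1}F^{2L}\Psi_-S^{-L}$. The orbit of $\Psi_-(\xi,u-L)$ consists of the points $(\xi+\alpha\delta_k,u+k+\delta_k)$, where
\[
\delta_{-L}=\psi_-(\xi,u-L),\qquad\delta_{k+1}=\delta_k+v_k(\delta_k).
\]
Elements of $\mathcal A$ of norm at most $\frac12\nu^{-2/3}$ may be substituted for $\delta$ in the power series of $v_k$ and $dZ_k/d\delta$. This at most doubles the bounds above. By induction, $\|\delta_k\|_{\mathcal A}\lesssim\varepsilon\nu=\nu^{-11/15}$, so the substitution is always allowed. Now
\[
\delta_{k+1}+Z_{k+1}(\delta_{k+1})=\delta_k+Z_k(\delta_k)+\big[Z_{k+1}(\delta_{k+1})-Z_{k+1}(\delta_k)\big].
\]
By \eqref{key}, the $2L$ brackets have total norm $\lesssim\varepsilon^2\nu^{5/3}=\varepsilon\nu^{-1/15}$. By \eqref{psi}, the maps $\Psi_-$ and $\Psi_+^{-1}$ contribute $\tO(\nu^{-7/3})$. Hence $\Delta_1$ extends holomorphically to our domain, and
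\begin{equation}\label{first}
\Big\|\Delta_1-\sum_{-L\le k<L}v(\xi,u+k)\Big\|_{\mathcal A}\lesssim\varepsilon\nu^{-1/15}.
\end{equation}

\smallskip\noindent\emph{Step 4: Fourier coefficients.}
Write $\Delta_1=\sum c_{l,m}\e(l\xi+mu)$ and $j=l-m$, so that $l\xi+mu=jx'+mt'$. As $\Delta_1$ is real, we may assume $m\ge0$. We compute $c_{l,m}$ on the torus $\Im\xi=-3\operatorname{sgn}j$, $\Im(\xi+u)=-H'$. There
\[
|\e(l\xi+mu)|=M_{l,m}:=e^{6\pi|j|+2\pi H'm}.
\]
With $y=\Im u$ on this torus, the sum in \eqref{first} contributes
\[
I_{l,m}=\int_{-L+iy}^{L+iy}V_l(u)\,\e(l\Phi(u)-mu)\,du .
\]
For each fixed $j$, \eqref{first} gives $\sum_lM_{l,m}|c_{l,m}-I_{l,m}|\lesssim\varepsilon\nu^{-1/15}$. The weight of $c_{l,m}$ in $\|\cdot\|_{\nu'}$ is $M_{l,m}e^{-4\pi|j|}$, and we can sum over $j$. The terms with $l=0$ are negligible by \eqref{Vl}. So the lemma follows, with $A=c_{1,1}$, once we show
\begin{gather}
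M_{l,m}|I_{l,m}|\lesssim\varepsilon_l\nu^{-1/15}\qquad\text{for }l\ne0,\ (l,m)\ne(1,1),\label{I}\\
|I_{1,1}|=\nu^{-7/3-\lambda+o(1)}.\label{I11}
\end{gather}
If $|l|\sigma\ge5$, then \eqref{I} follows directly from \eqref{weight}. We may thus assume $|l|\le5/\sigma$, and then $e^{2\pi|l||H'-H|}\le\exp(C\ln^{1/3}\nu)\lesssim1$.

\smallskip\noindent\emph{Case $0\le m<l$.}
Here $M_{l,m}\sup|V_l|\lesssim\varepsilon_l(e^{6\pi}\kappa)^j$ with $j\ge1$. Move the path to $[-L,L]$. On the two vertical sides $|\Phi'|\le C\ln^{-4}\nu$. So $|\e(l\Phi-mu)|$ is at most $1$ there if $m\ge l/2$, and at most $e^l\le e^{2j}$ otherwise. These sides contribute $\lesssim\varepsilon_l\kappa$ to \eqref{I}.

Since $\kappa\nu^{8/15}=\nu^{-1/15}$, it suffices to bound the real integral by $\tO(\nu^{8/15})\sup|V_l|$. As in Step 2, we always have the bound $\tO((\nu^2/l)^{1/3})\sup|V_l|$. This is enough when $l\ge\nu^{2/5}$. Let $l<\nu^{2/5}$. Then $l\Phi'-m=j-l\vartheta\ge1/2$ for $|s|\le\nu l^{-1/2}/C$, and $1/\nu\lesssim|l\Phi''|$ for the other $s$. Lemma \ref{vdc} gives the bound $\tO(\nu^{1/2})\sup|V_l|$.

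\smallskip\noindent\emph{Case $m\ge l$.}
Put
\[
\beta=-\tfrac12\Phi'''(0)=\pi^2\nu^{-2}(1+o(1)),\qquad Y=\sqrt{\sigma/\beta}\asymp\nu^{2/3}\ln^{1/3}\nu,
\]
and $\Lambda=\frac{4\pi}3\sigma Y$. Then $\Lambda=(\frac43+o(1))\nu\sigma^{3/2}$, so $e^{-\Lambda}=\nu^{-2/3-\lambda+o(1)}$. Move the path down to $\Im u=-Y$. On the vertical sides $\Re\Phi'\asymp\ln^{-4}\nu$. Hence $|\e(l\Phi-mu)|$ decays along them at an exponential rate at least $\ln^{-4}\nu/C$. By \eqref{weight}, they contribute $\lesssim\varepsilon_l\kappa^{0.98}$ to $M_{l,m}|I_{l,m}|$.

Let $u=s-iY$. For $\nu^{0.7}\le|s|\le L$,
\[
\Im(\Phi(u)-u)=Y\vartheta(s)+O(Y^3/\nu^2)\ge\nu^{1/20}.
\]
For $|s|\le\nu^{0.7}$ we have $\Phi(u)-u=\Phi(0)-\sigma u-\beta u^3/3+o(1)$, because $\Phi''(0)=0$. Therefore
\begin{equation}\label{saddle}
\e(\Phi(u)-u)=\e(\Phi(0))\exp\big(-\Lambda-2\pi\beta Ys^2-\tfrac{2\pi i}3\beta s^3+o(1)\big).
\end{equation}
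Thus on the whole horizontal path
\[
|\e(l\Phi-mu)|\le
\begin{cases}
(2e^{-\Lambda})^l\,e^{-2\pi Y(m-l)}&\text{if }l>0,\\
\exp(-|l|Y\ln^{-5}\nu-2\pi mY)&\text{if }l<0.
\end{cases}
\]
This gives \eqref{I} when $m>l$. It also gives \eqref{I} when $m=l\ge2$, since $Le^{-2\Lambda}\le\nu^{-0.3}$.

Finally let $l=m=1$. The Gaussian in \eqref{saddle} has width $(\beta Y)^{-1/2}=\nu^{2/3+o(1)}$. On this scale the cubic term is of order $(\beta Y^3)^{-1/2}=o(1)$. By \eqref{Vl}, the horizontal integral has modulus
\[
\tfrac a2\,e^{-\Lambda}(2\beta Y)^{-1/2}(1+o(1))=\nu^{-7/3-\lambda+o(1)} .
\]
The vertical sides add only $\tO(\nu^{-7/3}\kappa^{0.98})$. This proves \eqref{I11}.
\end{proof}

\subsubsection{Passage through the bottleneck.}

\begin{Lemma}\label{bottom}
On $\{|\Im\xi|\le3,\ |\Im u|\le R/4\}$ the function $\Delta_2$ is holomorphic and $O(\ln\nu)$. Its mean over $u\in[0,1]$ is
\[
\bar\Delta_2(\xi)=I\e(\xi)+\bar I\e(-\xi)+\tO(\nu^{-13/30}),\qquad|I|\asymp a\nu^{7/3}.
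\]
\end{Lemma}

\begin{proof}
Consider $u=s+iy$ with $L-R\le s\le T-L+R$ and $|y|\le R$, and let $|\Im\xi|\le5$. Here $\gamma(s)\le C\ln^{-4}\nu$, so \eqref{v} applies. The harmonics $|l|\ge2$ of $w$ contribute $O(\varepsilon\kappa^2)$. By \eqref{V},
\[
v=\sum_\pm\frac{w_{\pm1}(X(s))\,e^{\mp2\pi y\Phi'(s)}}{\gamma(s)}\,\e\big(\pm(\xi+\Phi(s))\big)+\tO(\varepsilon\kappa^2\nu).
\]
Over at most $T$ iterates, the errors add up to $\tO(\varepsilon\kappa^2\nu^{5/2})=\tO(\nu^{-13/30})$. The two amplitudes have supremum and variation at most $Ca\nu$.

Let $X(s_b)=x_b$ and $\tau=\nu^{4/3}$. We have $|\gamma(s_b)-\alpha|\tau=O(\nu^{-1/24})$. For bounded $z$ we also have $X(s_b+\tau z)-x_b=\nu^{-2/3}z(1+o(1))$. Hence
\[
\tau\Phi'(s_b+\tau z)\longrightarrow\pi^2z^2
\]
locally uniformly. Fix $z_0\ge1$. On each side of $s_b$, for $|s-s_b|\ge z_0\tau$, the function $\Phi'$ is monotone with values in $[z_0^2/\tau,1/2]$. By Lemma \ref{vdc}(1), sums or integrals of the main terms over intervals in this range are $O(a\nu\tau/z_0^2)$. Take $z_0=1$ and use the trivial bound for $|s-s_b|\le\tau$. We find that all partial sums of $v(\xi,u+k)$ in our region are $O(a\nu\tau)=O(\ln\nu)$.

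Now let $|\Re u|\le2$, $|\Im u|\le R/4$ and $|\Im\xi|\le3$. Follow the orbit of $\Psi_+(\xi,u+L)$ for $[T]-2L$ iterates, with displacements $\delta_k$ as in Step 3 above. By \eqref{v},
\[
\Big|\delta_k-\delta_L-\sum_{L\le i<k}v(\xi,u+i)\Big|\le CaT\max_{i<k}|\delta_i|,\qquad aT\lesssim\nu^{-5/6}.
\]
By induction $\delta_k=O(\ln\nu)=o(R)$. The orbit therefore stays in our region and ends in the domain of $(Q\Psi_-Q^{-1})^{-1}$. This proves the first assertion. It also gives the formula for the mean, with
\[
I=\int_L^{[T]-L}\frac{w_1(X(s))}{\gamma(s)}\,\e(\Phi(s))\,ds .
\]
Let $\nu\to\infty$ and then $z_0\to\infty$. We obtain
\[
\frac{2|I|}{a\nu\tau}\longrightarrow\Big|\int_\R\e(\pi^2z^3/3)\,dz\Big|\ne0 .\qedhere
\]
\end{proof}

\subsubsection{End of one step.}\label{end}
Put $\varphi'=-\varphi/\alpha$. Since $\nu'=1+1/\alpha$, we have $t'=\nu'x'-\varphi'$. Hence $P'=S$ and $Q'=PS^{-1}$. Let $h$ be $\Psi_-$, read from the coordinates $(\varphi',x')$ to the coordinates $(\varphi,x)$. Write $K_2K_1=E_\Delta$, so that $\Delta=\Delta_1+\Delta_2\circ K_1$. By \eqref{mono} and \eqref{data}, the map $h^{-1}Q^{-1}P^{-n}F^Nh$ is
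\[
\varphi'\mapsto\varphi'+\alpha',\qquad x'\mapsto x'+\alpha(N+\alpha'-T+\Delta).
\]
So we put
\[
\mathcal Rf=(1+\alpha)(N+\alpha'-T+\Delta).
\]

By Lemma \ref{bottom}, the $m$-th Fourier coefficient of $\Delta_2$ in $u$ is $O(e^{-|m|R})$ for $m\ne0$. Expanding $\Delta_2\circ K_1$ in powers of $\Delta_1$ then gives
\[
\|\Delta_2\circ K_1-\bar\Delta_2\|_{\nu'}\lesssim\alpha\|\Delta_1\|_{\nu'}+\nu^{-10}\le\varepsilon\nu^{-1/2}.
\]
Thus the coefficients of $\e(x')$ and $\e(t')$ in $\mathcal Rf$ are $I(1+o(1))$ and $A(1+o(1))$. Translate $(x',t')$ so that both become positive, and absorb this translation into $h$. Then $\mathcal Rf$ has the form \eqref{form}, with
\begin{gather*}
\|q'-\cos^2\pi x'\|_{\nu'}\lesssim\nu^{-13/30},\qquad\|r'\|_{\nu'}\lesssim\varepsilon\nu^{-1/15},\\
\mu'=(1+\alpha)(N-T)+O(\ln\nu),\qquad B'\asymp a\nu^{7/3},\qquad a'=\nu^{-7/3-\lambda+o(1)} .
\end{gather*}
As $13/30>2/5$ and $1/15>1/50$, we have $(q',r')\in\mathcal K(\nu')$. On the faces of $\mathcal I(\nu)$ we find:
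\begin{itemize}
\item if $\mu\nu=1\pm\nu^{-3/8}$, then $\mu'=\pm(\frac12+o(1))\nu^{9/8}$, by \eqref{T};
\item if $a\nu^{7/3}=(\ln\nu)^{\pm1}$, then $B'\asymp(\ln\nu)^{\pm1}$;
\item if $\lambda=\pm1/200$, then $a'\nu^{7/3}=\nu^{\mp1/200+o(1)}$.
\end{itemize}
This is the crossing property. The objects $G$, $X$ and $\Psi_-$ depend continuously on $f$, and so does $\mathcal Rf$.

Assertions (1) and (2) hold by construction, with $\hat u=u+L$. For (3), note that the region $|x|\le100$ is reached from the box at $-L$ in $O(T)$ iterates of $F^{\pm1}$. By \eqref{v} and \eqref{psi}, the derivative of $\Psi_-$ along fibres is $1+O(aT)$ there. Also $\partial u/\partial x'=1/\alpha$ and $dx/du=G(x)/\nu$. This gives the formula. The bound on $\partial x/\partial\varphi'$ follows from the chain rule over the same iterates. Proposition \ref{renorm} is proved. \qed

\subsection{The first step.}
Let $N$ be a large integer, let $\alpha'\in(0,1)$, and put $\nu=N+\alpha'$ and $\alpha=1/\nu$. Let $F$ be the Arnold map \eqref{arnold}. We allow an added real analytic term on $\T^2$ bounded by $\nu^{-5}$ on $\{|\Im\varphi|,|\Im x|\le\ln\nu\}$. Now $P(\varphi,x)=(\varphi-1,x)$ and $Q(\varphi,x)=(\varphi,x+1)$.

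We describe the positive parameters $p,b,c$ by the triple $(T,\lambda,cb\nu^3)$, where
\[
T=(p^2-b^2)^{-1/2},\qquad e^{-1/b}=\nu^{-7/3-\lambda}.
\]
This triple ranges over the box
\[
\mathcal I_0:\qquad|T-\nu|\le\ln\nu,\qquad|\lambda|\le\tfrac1{200},\qquad\tfrac12\le cb\nu^3\le2 .
\]
Thus $b\asymp1/\ln\nu$, $p-b\lesssim\nu^{-2}$ and $c\lesssim\nu^{-3}$.

\begin{Proposition}\label{initial}
There is a continuous map $\mathcal R_0:\mathcal I_0\to\R^3\times\mathcal K(\nu)$ whose first component crosses $\mathcal I(\nu)$, with the following property. For $F'=F_{\nu,\alpha',\mathcal R_0(p,b,c)}$ there is an analytic diffeomorphism $h$ of $\R^2$ which satisfies Proposition \ref{renorm}(2) and
\[
hP'h^{-1}=F,\qquad hQ'h^{-1}=P,\qquad hF'h^{-1}=Q^{-1}PF^N .
\]
\end{Proposition}

\begin{proof}
Let $X$ solve $\dot X=p+b\cos2\pi X$ with $X(0)=0$, and put $\gamma=\dot X$. Explicitly,
\[
\tan\pi X(u)=(p+b)T\tan\frac{\pi u}T,\qquad\frac1{\gamma(u)}=T^2\Big(p-b\cos\frac{2\pi u}T\Big).
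\]
We use the coordinates \eqref{coord} and take $R=\ln^3\nu$, $L=[\nu^{1/2}]$. This time the new variables are $x'=\xi$, $t'=u$ and $\varphi'=-\varphi/\alpha$. Then $t'=\nu x'-\varphi'$, $P'=S$ and $Q'=P$.

\smallskip\noindent\emph{The bottleneck.}
Let $d=\min(\Re u,T-\Re u)\ge L/4$, $|\Im u|\le d/2$ and $|\Im\varphi|\le6$. Then $\gamma'/\gamma$ and $c/\gamma$ are $O(1/d)$. We have $F=SE_v$, where
\[
\int_0^{1+v}\gamma(u+z)\,dz=\gamma(u)+c\cos2\pi\varphi+O(\nu^{-5}).
\]
On a slightly smaller region this gives
\[
v=-\frac{\gamma'}{2\gamma}+\frac{c\cos2\pi\varphi}{\gamma}+O(d^{-2})=O(1/d),\qquad\partial v=O(d^{-2}).
\]
So $\Psi_\pm$, $\Delta_1$ and $\Delta_2$ are defined as before, now with $\psi_\pm\lesssim\nu^{-1/2}$. Between $L$ and $T-L$ we have $\sum|v|=O(\ln\nu)$ and $\sum|\partial v|=O(1/L)$. The term $\gamma'/\gamma$ has integral zero over $[L,T-L]$, by symmetry. The last paragraph of the proof of Lemma \ref{bottom} now gives the conclusion of that lemma, with error $\tO(\nu^{-1/2})$ and
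\[
I=\frac c2\int_L^{T-L}\frac{\e(-\alpha s)}{\gamma(s)}\,ds .
\]
Since $\alpha T\to1$, we get $|I|=(\frac14+o(1))\,cb\nu^3$.

\smallskip\noindent\emph{The fast region.}
Put $\eta=1/(2\pi b)$ and $y=\eta\tan\pi x$. Then $y=u+\tO(\nu^{-1/2})$ for $|u|\le2L$. In the coordinate $y$, the parabolic map $x\mapsto x+b+b\cos2\pi x$ is
\[
\phi_\eta(y)=y+\Big(z\cot z-\frac y{y^2+\eta^2}\Big)^{-1},\qquad z=\frac{\eta}{y^2+\eta^2}.
\]
Let $\chi(y)=y-\frac12\ln(y^2+\eta^2)$ and $d_y=\min|y\mp i\eta|$. Fix a large absolute constant $R_1$. On the strip $|\Im y|\le\eta-R_1$ we have $|\Im(\chi(y)-y)|\le1$, $|\chi'-1|\le1/2$, and
\begin{equation}\label{abel}
\chi\circ\phi_\eta-\chi-1=O(d_y^{-2}).
\end{equation}
The derivative of the left side is $O(d_y^{-3})$. On the same strip, for $|y|\le2L$ and $|\Im\varphi|\le6$, the fibre map of $F$ is $\phi_\eta+\tO(\nu^{-1})$.

Consider $2L$ iterates of $\phi_\eta$ or of $F$, starting near $-L$ with $|\Im y|\le\eta-2R_1+1$. Since $\Re y$ increases by at least $1/2$ at each iterate, the errors in \eqref{abel} and their derivatives have sum $O(1/R_1)$. So both orbits stay in the strip. If they start $\tO(\nu^{-1/2})$ apart, they remain $\tO(\nu^{-1/2})$ apart. Hence, for $|\Im\xi|\le3$, $|\Re u|\le\ln\nu$ and $|\Im u|\le\eta-2R_1$,
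\begin{equation}\label{D}
\Delta_1(\xi,u)=D(u)+\tO(\nu^{-1/2}),\qquad D(u)=\phi_\eta^{2L}(u-L)-u-L .
\end{equation}
The logarithms in $\chi$ at the two ends of the orbit differ by $o(1)$, so $D=O(1)$.

Next put $y=i\eta+W$ and $\tilde\chi=\chi-i\eta+\frac12\ln2\eta$. As $\eta\to\infty$, the map $\phi_\eta$ tends to $\phi_\infty(W)=We^{1/W}$, and $\tilde\chi$ tends to $\chi_\infty(W)=W-\frac12\ln(iW)$. Both limits are locally uniform on $\Im W\le-R_1$. The functions
\[
U_\pm=\lim_{k\to\infty}\big(\chi_\infty\circ\phi_\infty^{\pm k}\mp k\big)
\]
are Fatou coordinates of $\phi_\infty$. By \eqref{abel} and dominated convergence, $\tilde\chi\circ\phi_\eta^{\pm L}\mp L\to U_\pm$ locally uniformly on $\Im W\le-2R_1$.

Let $\zeta$ run over a fixed horizontal unit segment with $\Im\zeta$ very negative, and let $u=i\eta+\ln L-\frac12\ln2\eta+\zeta$. Then $\tilde\chi(u\pm L)\mp L=\zeta+o(1)$. So $\phi_\eta^L(u-L)-i\eta\to U_-^{-1}(\zeta)$, and
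\[
D(u)\longrightarrow U_+\circ U_-^{-1}(\zeta)-\zeta .
\]
By Lemma \ref{horn}, the coefficient $\bar A$ of $\e(-u)$ in $\Delta_1$ has modulus
\[
(|A_1|+o(1))\,e^{-2\pi\eta}\asymp\nu^{-7/3-\lambda}.
\]
By \eqref{D}, the coefficient of $\e(l\xi+mu)$ is $O((Ce^{-2\pi\eta})^{|m|})$. When $l\ne0$ it carries an extra factor $\tO(\nu^{-1/2})e^{-6\pi|l|}$. So the conclusion of Lemma \ref{top} holds for $\Delta_1-\bar\Delta_1$, where $\bar\Delta_1(\xi)$ is the mean over $u$. This mean is a bounded constant plus $\tO(\nu^{-1/2})$.

\smallskip\noindent\emph{Conclusion.}
We proceed as in Section \ref{end}. The new function is $\nu-T+\Delta$. The only change is that $\Delta_2\circ K_1$ is compared with $\bar\Delta_2(\xi+\alpha\bar\Delta_1(\xi))$. This depends on $x'$ alone and equals $\bar\Delta_2+\tO(1/\nu)$. After the normalizing translation we obtain $(q',r')\in\mathcal K(\nu)$ and
\[
\mu'=\nu-T+O(1),\qquad B'=(1+o(1))\,cb\nu^3,\qquad a'\asymp\nu^{-7/3-\lambda}.
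\]
The crossing property follows.
\end{proof}

\subsection{Iteration and choice of parameters.}
We first choose the base frequency. Fix a large integer $N_0$ and put $\bar\nu_1=N_0$. According to the part of Theorem \ref{main} to be proved, let
\[
\text{(a)}\ \ \bar\nu_{j+1}=\bar\nu_j,\qquad\text{or}\qquad\text{(b)}\ \ \bar\nu_{j+1}=\bar\nu_j+\bar\nu_j^{1/3}\ln\bar\nu_j .
\]
Put $\nu_0=0$, $n_0=-1$, and $n_j=[\bar\nu_j-\bar\nu_j^{1/2}]$ for $j\ge1$.

\begin{Lemma}\label{arith}
For uncountably many $\alpha_0$ there are integers $N_1,N_2,\dots$ such that the numbers
\[
\nu_1=\frac1{\alpha_0},\qquad\nu_{j+1}=1+\frac1{\alpha_j}\ \ (j\ge1),\qquad\alpha_{j+1}=\frac{\nu_j-n_j}{\alpha_j}-N_j\ \ (j\ge0)
\]
satisfy $|\nu_j-\bar\nu_j|\le1$ for all $j\ge1$. In particular, \eqref{data} holds at each level $j\ge1$.
\end{Lemma}

\begin{proof}
We construct nested compact intervals $J_j$ of values of $\alpha_0$ with three properties. First, $|\nu_i-\bar\nu_i|\le1$ on $J_j$ for $i\le j$. Second, $\nu_{j+1}$ maps $J_j$ diffeomorphically onto $[\bar\nu_{j+1}-1,\bar\nu_{j+1}+1]$. Third, $|d\nu_j/d\nu_{j+1}|\le1/\bar\nu_j$. For $j=1$ this is possible because $\nu_1=N_0+1/(\nu_2-1)$.

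On $J_j$, the derivative of $(\nu_j-n_j)(\nu_{j+1}-1)$ with respect to $\nu_{j+1}$ is at least $\bar\nu_j^{1/2}-3$. So there are at least two integers $N_j$ for which $\nu_{j+2}=1+1/\alpha_{j+1}$ covers the required interval on a subinterval $J_{j+1}$. These subintervals are disjoint, and $|d\nu_{j+2}/d\nu_{j+1}|\ge\bar\nu_{j+1}$ on them. Distinct sequences of choices give distinct values of $\alpha_0$.
\end{proof}

Fix such an $\alpha_0$. Let $\mathcal R_j$, for $j\ge1$, be the map of Proposition \ref{renorm} at level $j$.

\begin{Lemma}\label{orbit}
There are parameters in $\mathcal I_0$ for which $f_1=\mathcal R_0(p,b,c)$ and $f_{j+1}=\mathcal R_jf_j$ satisfy $f_j\in\mathcal F(\nu_j)$ for all $j\ge1$.
\end{Lemma}

\begin{proof}
Put $\mathcal I_j=\mathcal I(\nu_j)$ for $j\geq1$. Fix $k$ and a point $y_k\in\mathcal I_k$. For $(y_0,\dots,y_{k-1})\in\prod_{j<k}\mathcal I_j$, define
\[
(Y_1,z_1)=\mathcal R_0(y_0),\qquad(Y_{j+1},z_{j+1})=\mathcal R_j(y_j,z_j).
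\]
This makes sense because $z_j$ always lies in $\mathcal K(\nu_j)$. By the crossing property, the components of $Y_{j+1}-y_{j+1}$ have opposite signs on opposite faces for the variable $y_j$. The Poincar\'e--Miranda theorem gives a point where all $3k$ components vanish. This is an orbit of length $k$. Let $k\to\infty$ and use compactness.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $F_0$ be the map given by Lemma \ref{orbit}. Its parameters tend to $0$ as $N_0\to\infty$. Since Proposition \ref{initial} allows a perturbation, we prove the last assertion of the theorem at the same time, with $s=\ln\nu_1$ and $\delta=\nu_1^{-5}$. We write $F_j,P_j,Q_j,G_j$ for the objects of level $j$. The map $h_j$ goes from level $j+1$ to level $j$.

\subsection{The rotation vector and the semi-conjugacy.}
Choose numbers $\rho_j$, $j\ge0$, with
\begin{equation}\label{rho}
\frac1{\rho_j}=N_j+\alpha_{j+1}-\frac{\rho_{j+1}}{\alpha_j},\qquad\Big|\frac1{\rho_j}-N_j\Big|\le1 .
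\end{equation}
They exist by compactness, since under the recursion the inequality at level $j+1$ implies the one at level $j$. For $j\ge1$ we have $\rho_j/\alpha_j=\nu_j^{-1/2}(1+o(1))$.

\begin{Lemma}\label{dio}
We have $(\alpha_0,\rho_0)\in DC(4)$. For every $j$, the translation by $(\alpha_j,\rho_j)$ is minimal on $\R^2/\langle P_j,Q_j\rangle$.
\end{Lemma}

\begin{proof}
The relations in Propositions \ref{renorm} and \ref{initial} are unimodular. So we may regard the triples $(P_j,Q_j,F_j)$ as bases of one group $\Z^3$. Let $k:\Z^3\to\Z$ be a nonzero homomorphism, and put
\[
l_j=k(P_j),\qquad\zeta_j=k(Q_j)+\nu_jl_j,\qquad d_j=k(F_j)-\zeta_j\rho_j+l_j\alpha_j .
\]
As $k$ varies, $d_j$ runs over the small divisors of level $j$. The relations give $l_{j+1}=k(F_j)$, $\zeta_{j+1}=l_j+l_{j+1}/\alpha_j$ and $k(F_{j+1})=-\zeta_j+(\nu_j-n_j)l_j+N_jl_{j+1}$. With \eqref{rho}, this yields
\[
l_{j+1}=\rho_j\zeta_j-\alpha_jl_j+d_j,\qquad\zeta_{j+1}=\frac{\rho_j\zeta_j+d_j}{\alpha_j},\qquad d_{j+1}=\frac{d_j}{\rho_j}.
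\]
Let $M_j=|l_j|+|\zeta_j|$ and $\Theta_j=\nu_1\cdots\nu_{j-1}$. For $j\ge1$ we get $M_{j+1}\le2\nu_j^{-1/2}M_j+\frac12|d_{j+1}|$. By induction,
\[
M_j\le\Theta_j^{-2/5}M_1+|d_j| .
\]
On the other hand $M_j+|d_j|\ge1$, because $k$ is integral and nonzero.

Take the first $j$ with $\Theta_j^{2/5}\ge2M_1$. Then $|d_j|\ge1/4$, so $|d_1|\ge\frac14\Theta_j^{-1.55}$. In the rest of this proof, constants may depend on $N_0$. Since $\nu_j=O(j^2)$, the choice of $j$ gives $\Theta_j\le C(1+M_1)^{2.55}$. Hence $|d_0|\ge|k|^{-4}/C$. In particular no $d_j$ vanishes, which gives minimality.
\end{proof}

\begin{Lemma}\label{dev}
The deviation $|x(F_j^kz)-x(z)-k\rho_j|$ is bounded in $z$ and $k$. For $j\ge1$ it is at most $16$.
\end{Lemma}

\begin{proof}
Let $D_j(k)$ be the supremum of the deviation over all $z$ and all times in $[0,k]$. Every orbit of $F_j$ meets the set $\Sigma=h_j\{0\le\hat u<1\}$. Let $z=h_j(z')\in\Sigma$ and $m\ge0$. By \eqref{rho},
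\[
\big|\hat u(F_{j+1}^mz')-\hat u(z')-m(N_j-1/\rho_j)\big|\le D_{j+1}(m)/\alpha_j .
\]
Put $k_m=mN_j-[\hat u(F_{j+1}^mz')]$. The conjugacy relations give $Q_j^{-m}P_j^{-mn_j}F_j^{k_m}z\in\Sigma$. Hence
\[
|x(F_j^{k_m}z)-m|\le1,\qquad|k_m\rho_j-m|\le1+\frac{\rho_j}{\alpha_j}D_{j+1}(m).
\]
Suppose $x(F_j^kz)\in[m,m+1)$ with $m\ge2$. As $x$ increases along orbits, $k_{m-2}<k<k_{m+2}$. Therefore
\[
|x(F_j^kz)-k\rho_j|\le4+\frac{\rho_j}{\alpha_j}D_{j+1}(m+2).
\]
A power of $Q_j$ moves any point to $2\le x<3$, and $x$ grows by at most $1/2$ per iterate. It follows that
\[
D_j(k)\le8+2\frac{\rho_j}{\alpha_j}\,D_{j+1}(5+k/2).
\]
For $k\ge10$, the finite number $D=\sup_{j\ge1}D_j(k)$ thus satisfies $D\le8+D/2$. This proves the bound for $j\ge1$. The same inequality then bounds $D_0$.
\end{proof}

So $F_0$ has fibred rotation number $\rho_0$, and Proposition \ref{js} gives a semi-conjugacy $(\varphi,\pi_0)$. Define
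\[
\pi_{j+1}=\Big(\frac{\alpha_j}{\rho_j}\,\pi_j-\varphi\Big)\circ h_j,\qquad\Pi_j=(\varphi,\pi_j).
\]
By the conjugacy relations and \eqref{rho}, $\pi_j-x$ is invariant under $P_j$ and $Q_j$, and $\pi_j\circ F_j=\pi_j+\rho_j$. Also $\pi_j$ is nondecreasing in $x$. The \emph{mass} of a segment of a fibre at level $j$ is the increment of $\pi_j$ along it. The map $h_j$ multiplies masses by $\rho_j/\alpha_j$.

We claim that
\begin{equation}\label{osc}
\operatorname{osc}(\pi_j-x)\le32\qquad(j\ge1).
\end{equation}
Let $Z$ be the closure of an orbit of $\langle F_j,P_j,Q_j\rangle$. By Lemma \ref{dev}, $\pi_j-x$ stays within $16$ of a constant on $Z$. By minimality, $\Pi_j(Z)=\R^2$. So any point lies between two points of $Z$ on its own fibre, at which $\pi_j$ is as close as we wish to its value at that point. This proves \eqref{osc}.

\subsection{Proof of Theorem \ref{main}(a).}
We first prove that $\Pi_0$ is a bi-H\"older homeomorphism. In case (a) we have $\alpha_j\nu_j=1+O(1/N_0)$, while $1-\max G_j\asymp(\ln N_0/N_0)^{2/3}$. By Proposition \ref{renorm}(3), on $\{|x|\le100\}$ the differentials of the maps $h_j^{-1}$, $j\geq 1$, are uniformly bounded and lower triangular. Their diagonal entries have modulus at least some $\theta>1$, and the first has modulus $1/\alpha_j\ge2\theta$. We also have $\Pi_{j+1}h_j^{-1}=\bar h_j^{-1}\Pi_j$, where the affine maps $\bar h_j^{-1}$ have the same properties. Use the norm $M|\varphi|+|x|$ with $M$ large. Then all these maps multiply distances by factors in a fixed interval $[\theta,\theta_1]$.

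Let $z\ne w$ be points of level $1$ at distance at most $64$. Move both into $\{|x|\le100\}$ by a power of $Q_1$, and apply $h_1^{-1}$. Repeat at the next levels until the distance exceeds $64$, say after $k$ steps. The distance then lies in $[64,64\theta_1]$. By \eqref{osc}, the distance between the images under $\Pi_{k+1}$ lies in $[32,96\theta_1]$. Going back to level $1$,
\[
32\,\theta_1^{-k}\ \le\ \|z-w\|,\ \|\Pi_1z-\Pi_1w\|\ \le\ 96\,\theta_1\theta^{-k}.
\]
Points at distance more than $64$ have distinct images, by \eqref{osc}. So $\Pi_1$ is injective and locally bi-H\"older. The same holds for $\Pi_0$, because $h_0$ is a diffeomorphism.

We now prove singularity. Call a segment of a fibre at level $j\ge1$ a \emph{cell} if its mass lies in $[1,2]$. By \eqref{osc}, a cell has length at most $34$. Move a cell $J$ into $\{0\le x\le35\}$ by a power of $Q_j$. Its preimage under $h_j$ has mass $\asymp\nu_j^{1/2}$; cut this preimage into cells $J'$.

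On the preimage, $\partial x/\partial x'\asymp G_j(x)$. Hence $\ln G_j(x)$ is a Lipschitz function of $x'$, with an absolute constant. By \eqref{osc}, a unit segment meets only a bounded number of the cells $J'$. Using \eqref{G}, we obtain
\[
\sum_{J'}\sup_{J'}\Big(\frac{\partial x}{\partial x'}\Big)^{1/2}\le C\int G_j^{1/2}\,dx'\le C\int_0^1G_j^{-1/2}\,dx\le C\ln\nu_j .
\]
Start with a cell $J$ of level $1$ and repeat this subdivision $k$ times. We obtain a partition of $J$ into segments $I$. By the Cauchy--Schwarz inequality,
\[
\int_J\sqrt{\partial_x\pi_1}\,dx\le\sum_I\sqrt{|I|\operatorname{mass}(I)}\le C\prod_{j=1}^k\big(C\nu_j^{-1/4}\ln\nu_j\big).
\]
The right side tends to $0$. So $\partial_x\pi_1=0$ almost everywhere on every fibre, and the same holds for $\pi_0$.

The unique invariant measure of $F_0$ has conditional measures $d\pi_0(\varphi,\cdot)$ on the fibres. It is therefore singular. A $C^1$ conjugacy to a translation would give an absolutely continuous invariant measure, so there is none. \qed

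\subsection{Proof of Theorem \ref{main}(b).}
Put $r_j=\nu_j^{-1/3}$ and $\theta_j=\nu_j^{-2/3}\ln\nu_j$. In case (b),
\[
\frac1{\alpha_j\nu_j}=1+\theta_j+O(1/\nu_j),\qquad r_{j+1}=r_j\big(1-(\tfrac13+o(1))\theta_j\big).
\]
Let $x_j$ be the maximum point of $G_j$ near $0$. For $|x-x_j|\le2r_j$ we have $G_j(x)=1-o(\theta_j)$. By Proposition \ref{renorm}(3),
\begin{equation}\label{expand}
\partial x/\partial x'\ge1+0.9\,\theta_j\qquad\text{where }|x-x_j|\le2r_j .
\end{equation}
Call the segments $\{\varphi\}\times[x_j-r_j,x_j+r_j]$ \emph{central}. Let $m_j$ be the least mass of a central segment of level $j$. The minimum is attained, by periodicity in $\varphi$.

Take a central segment of level $j+1$. Powers of $P_{j+1}$ keep it central and preserve its mass. Under $h_j$ they correspond to powers of $F_j$, whose steps are at most $2/\nu_j$. So we may assume that $h_j$ sends its midpoint to a point with $|x-x_j|\le2/\nu_j$. By \eqref{expand}, the image of the segment extends on each side of this point by at least
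\[
(1+0.9\,\theta_j)\,r_{j+1}\ge r_j+\tfrac12r_j\theta_j=r_j+\frac{\ln\nu_j}{2\nu_j}.
\]
The image therefore contains a central segment of level $j$. Hence
\[
m_j\le(\rho_j/\alpha_j)\,m_{j+1}\le m_{j+1}/2 .
\]
Since $m_j\le33$ for all $j$ by \eqref{osc}, we conclude that $m_1=0$. Thus $\Pi_0$ collapses a segment of a fibre.

Suppose that a homeomorphism $H$ conjugated $F_0$ to a translation $T'$. Then $\Pi_0H^{-1}$ would intertwine $T'$ with $T_{\alpha_0,\rho_0}$, and would be homotopic to an automorphism of $\T^2$. This automorphism would send the vector of $T'$ to $(\alpha_0,\rho_0)$, so $T'$ would be minimal. The difference between $\Pi_0H^{-1}$ and the automorphism would be $T'$-invariant, hence constant. Then $\Pi_0$ would be injective, a contradiction. \qed

\subsection{Proof of Corollary \ref{dense}.}
It suffices to approximate the translation by a rational vector $k/m$, where $k\in\Z^2$ and $m\ge1$. Let $F$ and $\Pi$ be the lifts given by Theorem \ref{main}, and put
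\[
\tilde F(z)=\frac{F(mz)+k}m,\qquad\tilde\Pi(z)=\frac{\Pi(mz)}m .
\]
Then $\tilde F$ is an entire qpf circle diffeomorphism. The map $\tilde\Pi$ semi-conjugates it to the translation by $(k+(\alpha,\rho))/m$, and this vector lies in $DC(4)$. Being bi-H\"older, being singular on fibres and collapsing a segment all pass from $\Pi$ to $\tilde\Pi$. Finally, for fixed $m$ and $s$, the map $\tilde F$ tends to the translation by $k/m$ uniformly on the strip of width $s$ as $\epsilon\to0$. \qed

\end{document}
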